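\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Classification of ancient solutions for evolutionary crystal dislocation models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the ancient solutions with finitely many dislocations of the
one-dimensional evolutionary Peierls-Nabarro equation, for a fractional
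Laplacian of any order $2s\in(0,2)$ and an even periodic multi-well potential.
Apart from constants and stationary layers, every such solution splits, as
$t\to-\infty$, into $N\ge2$ layers of alternating orientation that follow a
unique self-similar law. For each $N$, these solutions exist and form exactly an
$N$-parameter family. In particular, the two-dislocation solution conjectured by
Cozzi, D\'avila and del Pino exists and is unique. The family describes the
collision of alternating dislocations up to exponentially small errors. In the
original model of Peierls and Nabarro, all its members are sums of arctangents at
large negative times.
\end{abstract}

\maketitle

\section{Introduction and main results}

In the theory of Peierls \cite{P40} and Nabarro \cite{N47}, a dislocation is a
thin region across which the displacement of a crystal passes from one rest
position of the lattice to the next. The time-dependent version of the theory,
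proposed in \cite{MBW98} and studied in greater generality in
\cite{GM12,DPV15,DFV14}, is the equation
\begin{equation}\label{eq}
\partial_t u+(-\Delta)^s u+W'(u)=0,\qquad
(-\Delta)^s v(x):=\mathrm{P.V.}\int_\R\frac{v(x)-v(y)}{|x-y|^{1+2s}}\,dy,
\end{equation}
for $x\in\R$. Throughout the paper, $s\in(0,1)$ and $W\in C^{4,1}(\R)$ satisfies
\begin{equation}\label{W}
W(r+1)=W(r)=W(-r),\qquad W>0\text{ in }(0,1),\qquad W(0)=0<W''(0).
\end{equation}
Hence, if $u$ is a solution, so is $k\pm u$ for every $k\in\Z$.

A single dislocation is represented by the \emph{layer} $w$, the unique increasing
stationary solution with $w(-\infty)=0$, $w(0)=1/2$, and $w(+\infty)=1$; see
\cite{CS15,PSV13}. Several dislocations, with orientations $q_i\in\{-1,1\}$ and
positions $\xi_1<\dots<\xi_N$, are represented by
\[
z_\xi(x):=\sum_{i=1}^N q_i\,w(x-\xi_i).
\]
When the least gap $d(\xi):=\min_i(\xi_{i+1}-\xi_i)$ is large, the positions
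approximately obey
\begin{equation}\label{ode}
\dot\xi=F(\xi),\qquad
F_i(\xi):=\frac{\gamma}{2s}\sum_{j\ne i}q_iq_j
\frac{\xi_i-\xi_j}{|\xi_i-\xi_j|^{1+2s}},\qquad \gamma:=\|w'\|_{L^2(\R)}^{-2}.
\end{equation}

Equally oriented dislocations repel each other. For this case, Cozzi, D\'avila \&
del Pino \cite{CDdP} constructed solutions whose layers separate like
$t^{1/(1+2s)}$ as $t\to+\infty$. Dislocations of opposite orientation attract
and collide. Patrizi \& Valdinoci \cite{PV15,PV16,PV17} studied the motion up to
the first collision and the relaxation that follows it, and van Meurs \& Patrizi
\cite{vMP24} justified \eqref{ode} through all collisions for $s=1/2$. These works
determine the large-scale motion, but not the shape of the solution during a
collision. That shape should be an \emph{ancient solution}, that is, a bounded
solution defined for all large negative times. The existence of one made of two
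opposite layers is conjectured in \cite[Remark~1.3]{CDdP}. We are not aware of
an earlier proof of this conjecture.

Here we determine all the ancient solutions with finitely many dislocations. We
say that $u$ has \emph{finitely many dislocations} if
\begin{equation}\label{finite}
\limsup_{t\to-\infty}\big|\{x\in\R:\dist(u(x,t),\Z)>\delta\}\big|<\infty
\quad\text{for every }\delta>0.
\end{equation}
This holds, for instance, if $\int_\R W(u)\,dx$ stays bounded as $t\to-\infty$.
No layer structure, symmetry, or smallness is assumed. Ancient solutions extend
uniquely to bounded solutions in $\R\times\R$, and we regard them as defined there.

We call the orientations $q_i=(-1)^{i-1}$ \emph{alternating}. We denote by $\A_N$
the set of ancient solutions for which, with alternating orientations and for some
positions $\xi(t)$,
\[
\|u(\cdot,t)-z_{\xi(t)}\|_{L^\infty(\R)}\to0\quad\text{and}\quad
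d(\xi(t))\to\infty\qquad\text{as }t\to-\infty.
\]
For $N=1$ we set $d:=\infty$. The elements of $\A_N$ clearly satisfy
\eqref{finite}. Our main result is the following.

\begin{theorem}\label{main}
Let $s\in(0,1)$ and let $W\in C^{4,1}(\R)$ satisfy \eqref{W}.
\begin{enumerate}
\item[(a)] If $u$ is an ancient solution of \eqref{eq} with finitely many
dislocations, then either $u$ is a constant integer or $k\pm u\in\A_N$ for some
$k\in\Z$, some choice of sign, and some $N\ge1$. The set $\A_1$ consists of the
translates of $w$.
\item[(b)] For $N\ge2$, the elements of $\A_N$, modulo translations in $x$ and
$t$, are in one-to-one correspondence with the points of the open simplex of
dimension $N-2$. In particular, $\A_2$ consists of the translates of a single
solution $U$, which is even in $x$ and non-increasing in $t$.
\item[(c)] Let $N\ge2$ and let $\beta$ be the unique solution of
$\beta+(1+2s)F(\beta)=0$ with $\beta_1<\dots<\beta_N$. Every $u\in\A_N$ takes
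values in $[0,1]$ and satisfies, as $t\to-\infty$,
\begin{equation}\label{asy}
\|u(\cdot,t)-z_{\xi(t)}\|_{L^\infty(\R)}=O\big(|t|^{-\frac{2s}{1+2s}}\big),
\qquad \xi(t)=\beta\,|t|^{\frac1{1+2s}}+h(t),
\end{equation}
where $h=O(1)$ if $s>1/2$, $h=O(\log|t|)$ if $s=1/2$, and
$h=O(|t|^{(1-2s)/(1+2s)})$ if $s<1/2$. As $t\to+\infty$, $u$ converges uniformly
to $0$ if $N$ is even and to a translate of $w$ if $N$ is odd.
\end{enumerate}
\end{theorem}

The point of the simplex in (b) records the ratios between the $N-1$ gaps at a
distinguished time; see Theorem~\ref{param}. Some restriction like \eqref{finite}
is needed, since it rules out, for example, the solutions that emanate from a
maximum point of $W$. We do not classify the solutions that violate
\eqref{finite}. We only show, in Appendix~\ref{app}, that their oscillation is at
most $1$ as well.

For the local Allen-Cahn equation, ancient solutions with two layers were
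constructed and characterized by Chen, Guo \& Ninomiya \cite{CGN06}, and solutions
with any number of layers were built by del Pino \& Gkikas \cite{dG18}. The result
closest in spirit to Theorem~\ref{main} is the classification of kink clusters for
wave equations by Jendrej \& Lawrie \cite{JL24}. In those problems only
neighboring layers interact at leading order. In \eqref{ode} all pairs interact,
some by attraction and some by repulsion. Moreover, for $s\le1/2$ even a single
layer has infinite energy.

The main new observation is that, despite this competition, $F$ is a
\emph{monotone} vector field when the orientations alternate. Backward in time,
system \eqref{ode} is therefore a contraction. We derive this from the hypermetric
inequality of metric geometry \cite{DL97}. The analysis near $z_\xi$ follows the
slow manifold ideas of \cite{CP89,FH89}, uses the decomposition of \cite{CDdP},
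and ends with a squeezing argument of the kind familiar from inertial manifolds
\cite{FST88}. That colliding particles must alternate in sign was shown for
\eqref{ode}, with $s=1/2$, in \cite{vMPP22}.

The next result shows that the solutions in $\A_N$ do govern collisions.

\begin{theorem}\label{coll}
Let $N\ge2$ and let the orientations be alternating. There exist $\delta,c,C>0$
with the following property. If $u$ solves \eqref{eq} for $t>0$, with a uniformly
continuous initial datum such that $\|u(\cdot,0)-z_y\|_{L^\infty(\R)}\le\delta$
and $d(y)\ge1/\delta$, then there are a time
$t_*\in[c\,d(y)^{1+2s},C\,d(y)^{1+2s}]$ and $V\in\A_N$ such that
\[
\|u(\cdot,t)-V(\cdot,t)\|_{L^\infty(\R)}\le Ce^{-ct_*}
\quad\text{for all }t\in[t_*/2,(1+c)t_*].
\]
At time $t_*$, the least gap between the layers of $u$ is at most $C$.
\end{theorem}

\begin{remark}
In \cite{GM12,PV15} one studies $u(x/\eps,t/\eps^{1+2s})$, with layers initially
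at distance of order $1/\eps$. In these variables, Theorem~\ref{coll} describes the
solution on a time interval of fixed length around the first collision, with error
$C\exp(-c\,\eps^{-1-2s})$. For $N=2$ the profile is always a translate of $U$. For
arbitrary orientations, see Remark~\ref{signs}.
\end{remark}

Toland \cite{T97} found in closed form all the bounded stationary solutions of the
original model, in which $s=1/2$ and $W$ is sinusoidal. Our last result is a
counterpart for ancient solutions.

\begin{theorem}\label{classical}
Let $s=1/2$ and $W(r)=\frac1{4\pi}(1-\cos2\pi r)$, so that
$w(x)=\frac12+\frac1\pi\arctan x$. For all sufficiently negative $t$, every
$u\in\A_N$ has the form
\begin{equation}\label{poles}
u(x,t)=\sum_{j=1}^Nq_j\,w\Big(\frac{x-a_j(t)}{b_j(t)}\Big),\qquad
\dot p_j=i\pi q_j\Big(1-b_j\prod_{l\ne j}\frac{p_j-\overline{p_l}}{p_j-p_l}\Big),
\end{equation}
where $b_j>0$, $p_j:=a_j+iq_jb_j$, and $q_j=(-1)^{j-1}$. For all $t\in\R$,
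\[
U=\frac1\pi\Big(\arctan\frac{x+a}{b}-\arctan\frac{x-a}{b}\Big),\qquad
\dot a=-\frac{\pi ab^2}{a^2+b^2},\qquad \dot b=\pi-\frac{\pi a^2b}{a^2+b^2}.
\]
\end{theorem}

The pole ansatz is classical for equations involving the Hilbert transform; see,
e.g., \cite{AFK87}. The content of Theorem~\ref{classical} is that it captures
every ancient solution with finitely many dislocations.

Section~\ref{not} fixes the notation, and Section~\ref{out} reduces the proof of
Theorem~\ref{main} to five statements. These are proved in
Sections~\ref{dyn}--\ref{res}. Section~\ref{col} deals with collisions and with the
limit $t\to+\infty$, and Section~\ref{cla} with the original model.
Appendix~\ref{app} is independent of the rest.

\section{Notation}\label{not}

We write $\|\cdot\|$ for the norm of $L^\infty(\R)$, $\langle f,g\rangle:=\int_\R
fg$, and $u(t):=u(\cdot,t)$. We set $\BB_N:=\{\xi\in\R^N:\xi_1<\dots<\xi_N\}$ and
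$m:=W''(0)/2$, and we fix $\delta_W\in(0,1/4)$ such that $W''\ge m$ in
$[-\delta_W,\delta_W]$. Unless otherwise stated, the positive constants $c,C,\mu$
depend only on $s$, $W$, and $N$.

\subsection{Known facts}
Solutions are bounded mild solutions. Existence, uniqueness, comparison, and
H\"older estimates can be found in \cite[Section~6]{CDdP}. By the usual bootstrap,
$u_x,u_{xx},u_t,u_{tx}$ are bounded and H\"older continuous away from the initial
time. Thus, bounded sequences of solutions are compact in $C^1_{\rm loc}$. Let
$G_t$ be the heat kernel of $(-\Delta)^s$. It satisfies $G_t(x)\le
Ct|x|^{-1-2s}$, and if $\phi_t+(-\Delta)^s\phi+b\phi=0$ with $|b|\le B$, then
\begin{equation}\label{gron}
|\phi(t)|\le e^{Bt}\,G_t*|\phi(0)|.
\end{equation}

The function $w'$ is positive and even. By \cite[Section~5]{CDdP},
\begin{equation}\label{wdecay}
w'+|w''|+|w'''|\le\frac{C}{(1+|x|)^{1+2s}},\qquad
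\Big|w-\chi_{(0,\infty)}+\frac{1}{2sW''(0)}\frac{x}{|x|^{1+2s}}\Big|
\le\frac{C}{|x|^{4s}}.
\end{equation}
The operator $H:=(-\Delta)^s+W''(w)$ satisfies $Hw'=0$ and
\begin{equation}\label{gap}
\langle Hv,v\rangle\ge c\|v\|_{L^2}^2\quad\text{whenever }v\in H^s(\R)
\text{ and }\langle v,w'\rangle=0;
\end{equation}
see \cite[Lemma~5.3]{DPV15} and the proof of \cite[Lemma~6.8]{CDdP}. Finally, by
\cite[Proposition~C.1]{CDdP}:
\begin{itemize}
\item[(S)] a bounded stationary solution with integer limits at $\pm\infty$ is
either constant or of the form $k\pm w(\cdot-a)$, with $k\in\Z$ and $a\in\R$.
\end{itemize}

\subsection{Centers}
Fix $N$ and the orientations. For $\xi\in\BB_N$, let
\[
Z_i:=w'(\cdot-\xi_i),\qquad P_\xi\phi:=\gamma\sum_{i=1}^N\langle\phi,Z_i\rangle Z_i.
\]
By \eqref{wdecay}, $\gamma\langle Z_i,Z_j\rangle=\delta_{ij}+O(d(\xi)^{-1-2s})$.
Suppose that $d(y)$ is large and $\|v-z_y\|$ is small. Near $y$, the Jacobian of
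$\xi\mapsto(\langle v-z_\xi,Z_i\rangle)_i$ is close to
$\gamma^{-1}\operatorname{diag}(q_i)$. Hence this map has exactly one zero $\xi$ in
a fixed small neighborhood of $y$. It satisfies $|\xi-y|\le C\|v-z_y\|$ and is a
$C^1$ function of $v$. We call $\xi_1,\dots,\xi_N$ the \emph{centers} of $v$.

Given a small $\delta_0$ and a large $L_0$, we define
\[
\T:=\big\{z_\xi+\psi:\ d(\xi)\ge L_0,\ \|\psi\|\le\delta_0,\ P_\xi\psi=0\big\}.
\]
The graph of an element of $\T$ determines $N$ and the orientations, and it
determines $\xi$ up to a small error. The decomposition is therefore unique. For a
solution with $u(t)\in\T$ we write $u(t)=z_{\xi(t)}+\psi(t)$ and $d=d(\xi(t))$.

\section{Outline of the proof of Theorem~\ref{main}}\label{out}

The first ingredient concerns system \eqref{ode} alone.

\begin{proposition}\label{odeprop}
Let $N\ge2$ and let the orientations be alternating. Then
\begin{equation}\label{mono}
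(F(\xi)-F(\tilde\xi))\cdot(\xi-\tilde\xi)\ge0\quad\text{for all }\xi,\tilde\xi\in\BB_N.
\end{equation}
The field $F$ never vanishes, and $\varrho:=|F|^{-1/(2s)}$ satisfies
\begin{equation}\label{rho}
cd\le\varrho\le Cd,\qquad|\nabla\varrho|\le C,\qquad
-Cd^{-2s}\le\nabla\varrho\cdot F\le-cd^{-2s}.
\end{equation}
There is a unique $\beta\in\BB_N$ with $\beta+(1+2s)F(\beta)=0$.
\end{proposition}

The next two statements describe equation \eqref{eq} inside $\T$. They hold for
any $N\ge1$ and any orientations, provided $\delta_0$ is small and $L_0$ is large
in dependence of $\delta_0$.

\begin{proposition}\label{tube}
Let $u$ be a solution with $u(t)\in\T$ for $t\in[t_1,t_2]$. Then, in this interval,
\begin{equation}\label{est}
\|\psi\|\le C(d^{-2s}+\sigma),\qquad|\dot\xi-F(\xi)|\le C(d^{-4s}+\sigma),\qquad
\sigma(t):=e^{-\mu(t-t_1)}\|\psi(t_1)\|,
\end{equation}
with $C$ and $\mu$ independent of $\delta_0$ and $L_0$.
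\end{proposition}

\begin{proposition}\label{squeeze}
Let $u,\tilde u$ be solutions that lie in $\T$ for $t\in[t_1,t_2]$ and have the
same centers at time $t_2$. Then
$\|u(t)-\tilde u(t)\|\le Ce^{-\mu(t-t_1)}$ for all $t\in[t_1,t_2]$.
\end{proposition}

We now fix $\delta_0$, then $L_0$, and then a small $\delta_1>0$, in such a way
that \eqref{est} gives the following property.
\begin{itemize}
\item[(E)] If $u(t_1)\in\T$ and $\|\psi(t_1)\|\le\delta_1$, then $u$ stays in
$\T$, with $\|\psi\|\le\delta_0/2$ and $|\dot\xi|\le1$, for as long as $d>L_0$.
\end{itemize}
For $N\ge2$ and alternating orientations, we also take $L_0$ so large that
\eqref{rho} and \eqref{est} give, for $\varrho(t):=\varrho(\xi(t))$,
\begin{equation}\label{lyap}
-C\varrho^{-2s}-C\sigma\le\dot\varrho\le-c\varrho^{-2s}+C\sigma.
\end{equation}
Finally, we fix $L$ such that $\varrho\ge L$ implies $d\ge2L_0$, and we set
$\Sigma:=\{\zeta\in\BB_N:\varrho(\zeta)=L\}$.

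\begin{theorem}\label{param}
Let $N\ge2$ and let the orientations be alternating. An ancient solution belongs to
$\A_N$ if and only if it lies in $\T$ for all sufficiently negative times, and in
that case it satisfies \eqref{asy}. For each $\zeta\in\Sigma$ there is exactly one
ancient solution $U_\zeta$ that lies in $\T$ for all $t\le0$ and has centers
$\zeta$ at $t=0$. The map $(\zeta,t_0)\mapsto U_\zeta(\cdot,\cdot-t_0)$ is a
bijection from $\Sigma\times\R$ onto $\A_N$.
\end{theorem}

\begin{theorem}\label{resol}
Let $u$ be an ancient solution with finitely many dislocations that is not a
constant integer. Then there are $N\ge1$, $k\in\Z$, and a sign such that
$k\pm u(t)\in\T$, with $N$ alternating layers, for all sufficiently negative $t$.
\end{theorem}

These results give most of Theorem~\ref{main}. If an ancient solution lies in $\T$
for $t\le t_2$, we may let $t_1\to-\infty$, so that \eqref{est} holds with
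$\sigma=0$. For $N=1$ this yields $\psi=0$ and $\dot\xi=0$. Part (a) then follows
from Theorems~\ref{param} and~\ref{resol}.

The function $\varrho$ is translation invariant and homogeneous of degree one.
Hence, modulo translations, a point of $\Sigma$ is determined by the ratios between
its gaps, and these ratios are arbitrary. This is the correspondence in (b).

The bounds $0\le u\le1$ in (c) follow from \eqref{asy}. Indeed, $0\le z_\xi\le1$,
and the constants $-\delta$ and $1+\delta$ are respectively a sub- and a
supersolution for small $\delta>0$. The properties of $U$ and the limits as
$t\to+\infty$ are proved in Section~\ref{col}.

\section{Analysis of the dynamical system \eqref{ode}}\label{dyn}

In this section the orientations are alternating. We begin with an elementary
inequality.

\begin{lemma}\label{hyper}
For all $x_1<\dots<x_n$ and $\eta\in\R^n$,
\[
\sum_{i<j}(-1)^{i+j}\,\frac{(\eta_j-\eta_i)^2}{x_j-x_i}\le0.
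\]
\end{lemma}

\begin{proof}
We may assume that $n$ is odd. Otherwise, we add a point $x_{n+1}$ with
$\eta_{n+1}=0$ and let $x_{n+1}\to+\infty$. Thus $\sum_iq_i=1$.

Given $y\in\R^n$, let $Q(r):=\sum_{y_i<r}q_i$. Since $Q$ takes integer values, we
have the hypermetric inequality
\begin{equation}\label{hm}
\sum_{i<j}q_iq_j|y_i-y_j|=\int_\R Q(r)\,(1-Q(r))\,dr\le0.
\end{equation}
Equality holds for $y=x$, because then $Q$ takes only the values $0$ and $1$. For
$a>0$ and $M\ge|b|/a$ we have $\int_{-M}^M|b-\theta a|\,d\theta=aM^2+b^2/a$. We
apply \eqref{hm} to $y=\eta-\theta x$ and integrate over $\theta\in[-M,M]$, with
$M$ large. This gives
\[
M^2\sum_{i<j}q_iq_j(x_j-x_i)+\sum_{i<j}q_iq_j\frac{(\eta_j-\eta_i)^2}{x_j-x_i}\le0,
\]
and the first sum vanishes.
\end{proof}

\begin{lemma}\label{hess}
Let $\xi\in\BB_N$, $d_i:=\xi_{i+1}-\xi_i$, and $d:=d(\xi)$. Then
\[
DF(\xi)\eta\cdot\eta\ge c\,d^2\sum_{i=1}^{N-1}
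\frac{(\eta_{i+1}-\eta_i)^2}{d_i^{3+2s}}\quad\text{for all }\eta\in\R^N.
\]
\end{lemma}

\begin{proof}
The matrix $DF(\xi)$ is symmetric, and
\[
DF(\xi)\eta\cdot\eta=-\gamma\sum_{i<j}q_iq_j
\frac{(\eta_j-\eta_i)^2}{(\xi_j-\xi_i)^{1+2s}}.
\]
Inserting the identity
$(\xi_j-\xi_i)^{-2s}=2s(1+2s)\iint_{\{a<\xi_i,\,b>\xi_j\}}(b-a)^{-2-2s}\,da\,db$,
we find
\[
DF(\xi)\eta\cdot\eta=2s(1+2s)\gamma\iint_{\{a<b\}}\frac{J(a,b)}{(b-a)^{2+2s}}\,da\,db,
\qquad
J(a,b):=-\!\!\sum_{a<\xi_i<\xi_j<b}\!\!q_iq_j\frac{(\eta_j-\eta_i)^2}{\xi_j-\xi_i}.
\]
The points in $(a,b)$ have consecutive indices, so $J\ge0$ by Lemma~\ref{hyper}.
On the rectangle $a\in(\xi_i-d,\xi_i)$, $b\in(\xi_{i+1},\xi_{i+1}+d)$, we have
$J=(\eta_{i+1}-\eta_i)^2/d_i$ and $b-a\le3d_i$. These rectangles are disjoint, and
the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{odeprop}]
Inequality \eqref{mono} follows from Lemma~\ref{hess}, as $\BB_N$ is convex.

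Clearly $|F|\le Cd^{-2s}$ and $|DF|\le Cd^{-1-2s}$. We claim that
\begin{equation}\label{FF}
DF\,F\cdot F\ge c\,d^{-1-6s}.
\end{equation}
By homogeneity we may take $d=1$. Suppose that the left-hand side tends to zero
along a sequence. Up to a subsequence, each gap converges in $[1,+\infty]$. Choose
a maximal block of $n\ge2$ consecutive points whose gaps stay bounded. After a
translation, it converges to some $\bar\xi\in\BB_n$, and the corresponding
components of $F$ converge to the field $F(\bar\xi)$ of the $n$-particle system. By
Lemma~\ref{hess}, the components of $F(\bar\xi)$ are all equal. Their sum is zero,
so $F(\bar\xi)=0$. By homogeneity, $DF(\bar\xi)\bar\xi=-2sF(\bar\xi)=0$. This
contradicts Lemma~\ref{hess} with $\eta=\bar\xi$, and proves \eqref{FF}.

From \eqref{FF} we get $|F|\ge cd^{-2s}$. Since
$\nabla\varrho=-\frac1{2s}|F|^{-2-1/(2s)}DF\,F$, all of \eqref{rho} follows.

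It remains to find $\beta$. Solve \eqref{ode} backward from any point of $\BB_N$.
By \eqref{rho}, the solution $\xi$ exists for all $t\le0$ and
$d(\xi(t))\ge c|t|^{1/(1+2s)}$. The curves $\xi^R(t):=R^{-1}\xi(R^{1+2s}t)$ also
solve \eqref{ode}. By \eqref{mono}, the distance between two solutions is
non-decreasing in $t$. Hence
\[
|\xi^R(t)-\xi^{R'}(t)|\le|1/R-1/R'|\,|\xi(0)|\quad\text{for }t\le0.
\]
As $R\to\infty$, the curves therefore converge to a solution for $t<0$ that is
invariant under this rescaling. It has the form $\beta|t|^{1/(1+2s)}$, with
$\beta\in\BB_N$ and $\beta+(1+2s)F(\beta)=0$. Uniqueness follows from \eqref{mono}.
\end{proof}

\section{The equation near $z_\xi$. Proofs of Propositions~\ref{tube} and~\ref{squeeze}}

\subsection{Linear theory}

\begin{lemma}\label{lin}
For each $\eps>0$ there exist $T\ge1$ and $\delta>0$ with the following property.
If $d(\xi)\ge1/\delta$, $|b-W''(z_\xi)|\le\delta$ in $\R\times[0,T]$, and $\phi$
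is a bounded solution of $\phi_t+(-\Delta)^s\phi+b\phi=0$, then
\[
\|\phi(T)-P_\xi\phi(0)\|\le\eps\|\phi(0)\|.
\]
\end{lemma}

\begin{proof}
We first treat one layer. Let $S(t)$ be the solution operator of $\phi_t+H\phi=0$
and let $\Pi\phi:=\gamma\langle\phi,w'\rangle w'$, so that $S(t)\Pi=\Pi S(t)=\Pi$.
As in \cite{FM77}, the function $C(1-e^{-mt})w'+e^{-mt}$ is a supersolution for
large $C$, because $Cmw'+W''(w)-m\ge0$.

Thus, if $\|\phi\|\le1$, we can write $S(t)\phi=\phi_1+\phi_2$ with
$|\phi_1|\le Cw'$ and $\|\phi_2\|\le e^{-mt}$. Then
\[
S(2t)\phi-\Pi\phi=S(t)(\phi_1-\Pi\phi_1)+(S(t)-\Pi)\phi_2.
\]
The second term is $O(e^{-mt})$. The first decays exponentially in $L^2$ by
\eqref{gap}, and hence in $L^\infty$ by \eqref{gron}. We may therefore fix $T\ge1$
such that $\|S(T)-\Pi\|_{L^\infty\to L^\infty}\le\eps/2$ and
$e^{-W''(0)T}\le\eps/2$.

Suppose that the lemma fails for this $T$ along a sequence $\delta_j\to0$, with
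$\|\phi_j(0)\|=1$, at points $x_j$. We pass to a subsequence and distinguish two
cases.

If $x_j-\xi^j_i$ is bounded for some $i$, we move $\xi^j_i$ to the origin. Then
$b_j\to W''(w)$ locally uniformly, and $\phi_j(0)$ converges weakly-$*$ to some
$\phi$ with $\|\phi\|\le1$. Hence $\phi_j(T)\to S(T)\phi$ and
$P_{\xi^j}\phi_j(0)\to\Pi\phi$, both locally uniformly.

Otherwise, we move $x_j$ to the origin. Then $b_j\to W''(0)$ and
$P_{\xi^j}\phi_j(0)\to0$ locally uniformly. In both cases the limit contradicts the
choice of $T$.
\end{proof}

\subsection{Estimates for $\psi$ and $\xi$}

\begin{proof}[Proof of Proposition~\ref{tube}]
Write $z=z_{\xi(t)}$ and $w_i=w(\cdot-\xi_i)$. Then
\begin{equation}\label{psi}
\psi_t+(-\Delta)^s\psi+W''(z)\psi=\sum_jq_j\dot\xi_jZ_j-\E-\NN,
\end{equation}
where $\E:=W'(z)-\sum_jq_jW'(w_j)$ and $\NN:=W'(z+\psi)-W'(z)-W''(z)\psi$. We have
$\|\NN\|\le C\|\psi\|^2$.

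We first compute $\langle\E,Z_i\rangle$, adapting \cite[Section~8]{CDdP}. At the
points whose nearest center is $\xi_i$, the function $z-q_iw_i$ differs by an
integer from
\[
\ell:=\sum_{j\ne i}q_j\big(w_j-\chi_{(\xi_j,\infty)}\big)=O(d^{-2s}).
\]
At these points, Taylor's formula gives
$\E=(W''(w_i)-W''(0))\,\ell+O(d^{-4s})$. In particular, $\|\E\|\le Cd^{-2s}$. By
\eqref{wdecay}, for $|x|\le d/2$,
\[
\ell(\xi_i+x)=-\frac{q_iF_i(\xi)}{\gamma W''(0)}+\ell_1x+O(d^{-2-2s}x^2+d^{-4s}),
\]
where $\ell_1$ does not depend on $x$. The function $(W''(w)-W''(0))w'$ is even, is
bounded by $C(1+|x|)^{-1-4s}$, and has integral $-W''(0)$. Also, the mass of $Z_i$
outside $\{|x-\xi_i|\le d/2\}$ is $O(d^{-2s})$. Therefore
\[
\langle\E,Z_i\rangle=\gamma^{-1}q_iF_i(\xi)+O(d^{-4s}).
\]

We now test \eqref{psi} against $Z_i$. Since $\langle\psi,Z_i\rangle=0$ at all
times, $|\langle\psi_t,Z_i\rangle|\le C|\dot\xi|\,\|\psi\|$. Since $Hw'=0$,
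\[
\langle(-\Delta)^s\psi+W''(z)\psi,Z_i\rangle
=\langle\psi,(W''(z)-W''(w_i))Z_i\rangle=O(d^{-2s}\|\psi\|).
\]
Solving the resulting linear system for $\dot\xi$, we obtain
\begin{equation}\label{speed}
|\dot\xi-F(\xi)|\le C(d^{-4s}+\|\psi\|^2).
\end{equation}
Consequently, the right-hand side of \eqref{psi} is bounded by
$C(d^{-2s}+\|\psi\|^2)$.

Let $T,\delta$ be given by Lemma~\ref{lin} for $\eps=1/4$. If $\delta_0$ is small
and $L_0$ is large, then by \eqref{speed} the centers move so little in a time $T$
that the lemma applies on $[t,t+T]$, with $b=W''(z)$ and $\xi=\xi(t)$. Recall that
$P_{\xi(t)}\psi(t)=0$. Using Duhamel's formula and \eqref{gron}, and absorbing the
quadratic term, we get
\[
\sup_{[t,t+T]}\|\psi\|\le C\big(\|\psi(t)\|+d(t)^{-2s}\big),\qquad
\|\psi(t+T)\|\le\tfrac12\|\psi(t)\|+Cd(t)^{-2s}.
\]
The first bound also holds on shorter intervals. Moreover, $d^{-2s}$ changes by a
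factor of at most $3/2$ in a time $T$. Iteration gives the first estimate in
\eqref{est}. The second then follows from \eqref{speed}.
\end{proof}

\subsection{The difference of two solutions}

\begin{proof}[Proof of Proposition~\ref{squeeze}]
Let $\phi:=u-\tilde u$ and $\Delta:=|\xi-\tilde\xi|$. We have
\[
\phi=-\sum_iq_i(\xi_i-\tilde\xi_i)Z_i+O(\Delta^2+\delta_0).
\]
For $\Delta\le1$, this gives $\|\phi\|\ge c\Delta-C(\Delta^2+\delta_0)$ and
$\|\phi-P_\xi\phi\|\le C(L_0^{-1-2s}\Delta+\Delta^2+\delta_0)$. Hence there are
$c_1,C_1>0$ such that
\begin{equation}\label{cone}
\Delta\le c_1\quad\text{and}\quad\|P_\xi\phi\|\le\tfrac12\|\phi\|
\qquad\Longrightarrow\qquad\Delta\le C_1\delta_0.
\end{equation}

Let $\eps>0$ be a small constant, and let $T,\delta$ be given by Lemma~\ref{lin}.
For the times $\tau_j:=t_2-jT\ge t_1$, write $\phi_j:=\phi(\tau_j)$ and
$P_j:=P_{\xi(\tau_j)}$. We show by induction that
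\begin{equation}\label{ind}
\|P_j\phi_j\|\le\tfrac12\|\phi_j\|\quad\text{and}\quad\Delta(\tau_j)\le C_1\delta_0.
\end{equation}
For $j=0$, both left-hand sides vanish.

Assume \eqref{ind} for some $j$. By \eqref{speed}, the centers of both solutions
have speed at most $C\delta_0$. Thus $\Delta\le CT\delta_0\le c_1$ in
$[\tau_{j+1},\tau_j]$, if $\delta_0$ is small. In this interval, $\phi$ solves the
linear equation with coefficient
\[
b=\int_0^1W''(\tilde u+r\phi)\,dr=W''(z_{\xi(\tau_{j+1})})+O(T\delta_0).
\]
For small $\delta_0$, Lemma~\ref{lin} therefore gives
\[
\|\phi_j-P_{j+1}\phi_{j+1}\|\le\eps\|\phi_{j+1}\|.
\]
Also, $\|P_jP_{j+1}-P_{j+1}\|_{L^\infty\to L^\infty}\le\eps$ if $\delta_0$ is small
and $L_0$ is large. It follows that $\|\phi_j-P_j\phi_j\|\le C\eps\|\phi_{j+1}\|$,
with $C$ independent of $\eps$. By \eqref{ind},
\[
\|\phi_j\|\le2C\eps\|\phi_{j+1}\|,\qquad
\|P_{j+1}\phi_{j+1}\|\le(2C+1)\eps\|\phi_{j+1}\|.
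\]
We fix $\eps$ with $(2C+1)\eps\le1/2$. Then \eqref{cone} gives \eqref{ind} for $j+1$.

Along the way we have shown that $\|\phi_j\|\le\frac12\|\phi_{j+1}\|$ for each $j$.
Since $\|\phi\|\le C$, the claim holds at the times $\tau_j$. By \eqref{gron}, it
holds at the intermediate times as well.
\end{proof}

\section{Solving backward in time. Proof of Theorem~\ref{param}}

\emph{Asymptotics.} Every element of $\A_N$ lies in $\T$ for sufficiently negative
times. Conversely, let $u$ be an ancient solution that lies in $\T$ for $t\le t_2$,
where we may take $t_2\le-1$. Then \eqref{est} and \eqref{lyap} hold with
$\sigma=0$, and so
\begin{equation}\label{rate}
-C\le\frac{d}{dt}\varrho^{1+2s}\le-c.
\end{equation}
Thus $d$ is comparable to $|t|^{1/(1+2s)}$ as $t\to-\infty$. This shows that
$u\in\A_N$ and gives the first estimate in \eqref{asy}.

The curve $\beta|t|^{1/(1+2s)}$ solves \eqref{ode} for $t<0$. By \eqref{mono} and
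\eqref{est}, the difference $h:=\xi-\beta|t|^{1/(1+2s)}$ satisfies
$\frac{d}{dt}|h|^2\ge-Cd^{-4s}|h|$. Hence
\[
|h(t)|\le|h(t_2)|+C\int_t^{t_2}d(\tau)^{-4s}\,d\tau,
\]
which gives the stated bounds on $h$.

\smallskip
\emph{Uniqueness of $U_\zeta$.} Apply Proposition~\ref{squeeze} with $t_2=0$ and let
$t_1\to-\infty$.

\smallskip
\emph{Existence of $U_\zeta$.} For $y\in\BB_N$, let $u^y$ be the solution with
$u^y(0)=z_y$. Let $\Omega$ be the set of pairs $(y,\tau)\in\BB_N\times[0,\infty)$
such that $u^y$ lies in $\T$, with $d>L_0$, throughout $[0,\tau]$. By (E) and
continuous dependence, $\Omega$ is relatively open. The map $\Xi(y,\tau)$ that
gives the centers of $u^y(\tau)$ is continuous in $\Omega$, and $\Xi(y,0)=y$.

Suppose that $\Xi(y,\tau)=\zeta$. For $u^y$ we have $\sigma=0$, so $\varrho$ is
decreasing, by \eqref{lyap}. Hence $\varrho\ge L$ and $d\ge2L_0$ in $[0,\tau]$.
Also, $\|\psi\|\le\delta_0/2$ and $|y-\zeta|\le\tau$, by (E). For every $\tau_0$,
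the set $\Xi^{-1}(\zeta)\cap\{\tau\le\tau_0\}$ is therefore a compact subset of
$\Omega$. By homotopy invariance, the Brouwer degree of $\Xi(\cdot,\tau)$ at
$\zeta$ does not depend on $\tau$, and so it equals $1$. Thus, for each $\tau$
there is a point $y_\tau$ with $\Xi(y_\tau,\tau)=\zeta$.

Along a sequence $\tau\to\infty$, the solutions $u^{y_\tau}(\cdot,\cdot+\tau)$
converge locally uniformly to an ancient solution. Their centers converge locally
uniformly for $t\le0$, because $|\dot\xi|\le1$. The conditions that define $\T$
pass to the limit, since $w'\in L^1(\R)$. The limit is the desired solution
$U_\zeta$.

\smallskip
\emph{The bijection.} Let $u\in\A_N$. By (E), it stays in $\T$ until $d$ reaches
$L_0$. Up to that time, $\varrho$ decreases from $+\infty$ according to
\eqref{rate}. Hence there is exactly one time $t_0$ such that $u$ lies in $\T$ for
$t\le t_0$ and $\zeta:=\xi(t_0)\in\Sigma$. By uniqueness,
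$u=U_\zeta(\cdot,\cdot-t_0)$. \qed

\section{Resolution into layers. Proof of Theorem~\ref{resol}}\label{res}

In this section the constants may depend on $u$. We first show that $u$ is close
to a sum of layers at many times. We then show that this description can be
continued backward indefinitely.

\subsection{Times of small dissipation}

\begin{lemma}\label{L1}
For all sufficiently negative $t$, we have
$\|u_x(t)\|_{L^1}+\|u_t(t)\|_{L^1}\le C$.
\end{lemma}

\begin{proof}
Let $K(t):=\{x:\dist(u(x,t),\Z)>\delta_W\}$. Each of $\phi=u_x$ and $\phi=u_t$ is a
bounded solution of
\[
\phi_t+(-\Delta)^s\phi+\max\{W''(u),m\}\,\phi=(m-W''(u))_+\,\phi.
\]
The right-hand side is bounded in absolute value by $C\chi_{K(t)}$. Comparing from
an initial time that tends to $-\infty$, we get
$|\phi(t)|\le C\int_0^\infty e^{-m\tau}G_\tau*\chi_{K(t-\tau)}\,d\tau$. The claim
follows from \eqref{finite}.
\end{proof}

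We call a time $t$ \emph{$\eps$-good, with $n$ layers}, if
\[
\|u(t)-k\mp z_y\|\le\eps\quad\text{and}\quad d(y)\ge1/\eps
\]
for some $k\in\Z$, some sign, and some $y\in\BB_n$ with alternating orientations.
We allow $n=0$, with $z_y:=0$. For small $\eps$, the number $n=n(t)$ is determined
by $u(t)$. By Lemma~\ref{L1}, it is bounded as $t\to-\infty$.

\begin{lemma}\label{good}
For every $\eps>0$ there exist $T_\eps$ and $t_\eps$ such that every interval of
length $T_\eps$ contained in $(-\infty,t_\eps]$ contains an $\eps$-good time.
\end{lemma}

\begin{proof}
The energy of $u$ may be infinite, so we truncate it. For the use of localized
energies in extended gradient systems, see \cite{GS01}. For small $\delta$, we
multiply $W$ by a cutoff function to get a periodic $W_\delta\ge0$ that vanishes
within distance $\delta$ of $\Z$ and satisfies $|W'-W_\delta'|\le C\delta$. Let
\[
E_\delta(t):=\frac14\iint_{\{|x-y|<1/\delta\}}
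\frac{|u(x,t)-u(y,t)|^2}{|x-y|^{1+2s}}\,dx\,dy+\int_\R W_\delta(u)\,dx.
\]
By Lemma~\ref{L1} and \eqref{finite}, $0\le E_\delta\le C_\delta$ for sufficiently
negative $t$. The part of $(-\Delta)^su$ that comes from $|x-y|\ge1/\delta$ is
$O(\delta^{2s})$. Hence
\[
\dot E_\delta=-\|u_t\|_{L^2}^2+O(\delta+\delta^{2s})\,\|u_t\|_{L^1}.
\]
It follows that every sufficiently negative interval whose length is large enough,
in dependence of $\delta$, contains a time at which
$\|u_t\|_{L^2}^2\le C(\delta+\delta^{2s})$.

It now suffices to prove that, if $t_j\to-\infty$ and $\|u_t(t_j)\|_{L^2}\to0$,
then $t_j$ is $\eps$-good for large $j$. Any $C^1_{\rm loc}$ limit of translates
$u(x_j+\cdot,t_j)$ is a bounded stationary solution. By \eqref{finite} and uniform
continuity, it has integer limits at $\pm\infty$. By (S), it is an integer or a
layer $k\pm w(\cdot-a)$.

Let $y^j$ be the set of points where $u(\cdot,t_j)\in\Z+\frac12$, each oriented by
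the sign of $u_x$. By the above and since $w'>0$, the mutual distances of these
points tend to infinity. Their number is bounded, by Lemma~\ref{L1}. Moreover,
along any sequence of points $x_j$, the distance of $u(x_j,t_j)-z_{y^j}(x_j)$ from
$\Z$ tends to zero. As $u(t_j)-z_{y^j}$ is continuous, it is uniformly close to a
single integer.

Two consecutive points with the same orientation would give $u(t_j)$ an oscillation
of at least $2-o(1)$. This is excluded by Proposition~\ref{osc}. Hence consecutive
orientations are opposite, and $t_j$ is $\eps$-good for large $j$.
\end{proof}

\subsection{Backward continuation}

Let $N(\eps)$ be the upper limit of $n(t)$ as $t\to-\infty$ through $\eps$-good
times. It is an integer and is non-decreasing in $\eps$, so it equals a constant
$N$ for all small $\eps$.

If $N=0$, then for each small $\eps$ the function $u(t)$ is within $\eps$ of an
integer at arbitrarily negative times. By comparison with constants, $u$ is a
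constant integer. Hence $N\ge1$.

We say that $u$ \emph{lies in the tube} at time $t$ if $k\pm u(t)\in\T$, with $N$
alternating layers, for some $k$ and some sign. These choices cannot change along
an interval of such times. Fix a small $\eps_1\le\delta_W/2$ such that
$N(\eps_1)=N$ and such that, at every $\eps_1$-good time with $N$ layers, $u$ lies
in the tube with $\|\psi\|\le\delta_1$. Let $T:=T_{\eps_1}$. Choose
$t'\le t_{\eps_1}$ such that $n(t)\le N$ at all $\eps_1$-good times $t\le t'$.

\begin{lemma}\label{back}
There is $D>0$ with the following property. If $u$ lies in the tube at a time
$t\le t'$, with $d\ge D$, then it lies in the tube throughout $[t^-,t]$, for some
$t^-\le t-1$.
\end{lemma}

\begin{proof}
Pick an $\eps_1$-good time $t^-\in[t-T-1,t-1]$, with positions $y$.

Suppose that $|u(t^-)-k|\le2\eps_1$ in $[x-R,x+R]$, for some $k\in\Z$. Consider the
solution whose datum at time $t^-$ is $u(t^-)$ truncated at the levels
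$k\pm2\eps_1$. It stays between these levels. Applying \eqref{gron} to its
difference with $u$, we get $|u(x,t)-k|\le3\eps_1$, provided $R$ is large in
dependence of $T$ and $\eps_1$.

On the other hand, $u(\xi_i(t),t)$ is close to $\Z+\frac12$. It follows that each
$\xi_i(t)$ is within a fixed distance $R'$ of some point of $y$. If $D>2R'$, these
points are distinct. As $n(t^-)\le N$, we conclude that $n(t^-)=N$ and
$d(y)\ge D-2R'$.

Thus $u$ lies in the tube at time $t^-$, with $\|\psi\|\le\delta_1$. If $D$ is
large, the least gap cannot drop to $L_0$ in a time $T+1$, since $|\dot\xi|\le1$.
By (E), $u$ stays in the tube up to time $t$.
\end{proof}

For $N=1$, the theorem follows by applying Lemma~\ref{back} repeatedly, starting
from an $\eps_1$-good time $t_0\le t'$ with one layer.

Let $N\ge2$. Since $N(\eps)=N$ for all small $\eps$, there are times $t_0\le t'$ at
which $u$ lies in the tube with $\varrho(t_0)$ as large as we wish. If $u$ lies in
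the tube throughout $[t_1,t_0]$, integrating \eqref{lyap} gives
\[
\varrho(t_1)\ge\varrho(t_0)-C,
\]
with $C$ independent of $t_1$. For $\varrho(t_0)$ large, this implies
$d(t_1)\ge D$. Hence Lemma~\ref{back} can again be applied indefinitely, and $u$
lies in the tube for all $t\le t_0$. \qed

\section{Collisions and the limit $t\to+\infty$}\label{col}

\begin{proof}[Proof of Theorem~\ref{coll}]
If $\delta$ is small, then $u(0)\in\T$, $\|\psi(0)\|\le\delta_1$, and $\varrho(0)$
is large and comparable to $d(y)$. Let $t_*$ be the first time at which
$\varrho=L$. By (E), $u$ lies in $\T$ up to that time.

The upper bound in \eqref{lyap} gives first $\varrho\le\varrho(0)+C$, and then
$t_*\le C\varrho(0)^{1+2s}$. The lower bound, used while
$\varrho\ge\varrho(0)/2$, gives $t_*\ge c\varrho(0)^{1+2s}$.

Let $V:=U_{\xi(t_*)}(\cdot,\cdot-t_*)$. By Proposition~\ref{squeeze},
$\|u(t)-V(t)\|\le Ce^{-\mu t}$ for $t\in[0,t_*]$. For $t\ge t_*$, estimate
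\eqref{gron} gives the bound $Ce^{-\mu t_*+C(t-t_*)}$. The theorem follows.
\end{proof}

\begin{remark}\label{signs}
For arbitrary orientations, first collisions are locally described by the same
solutions. Take $\delta_0,L_0$ admissible for every number of layers up to $N$. Let
$u_j$ have datum $z_{y^j}$, with $d(y^j)\to\infty$, and suppose that $d$ reaches
$2L_0$ at a first time $t_j<\infty$. Since $|\dot\xi|\le1$, we have $t_j\to\infty$.

Move $t_j$ and an endpoint of the shortest gap to the origin. Along a subsequence,
each center either converges locally uniformly or escapes to infinity, and $u_j$
converges to an ancient solution. Up to an integer, this solution lies in $\T$ for
$t\le0$, with $2\le n\le N$ layers. Consecutive layers are opposite, by
Proposition~\ref{osc}. Up to the symmetries $u\mapsto k\pm u$, the limit thus
belongs to $\A_n$, by Theorem~\ref{param}.
\end{remark}

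\begin{proof}[End of the proof of Theorem~\ref{main}]
\emph{The solution $U$.} For $N=2$, let $U:=U_\zeta$, where $\zeta$ is the point of
$\Sigma$ with $\zeta_1=-\zeta_2$. Let $u_R$ be the solution with datum
$z_{(-R,R)}$, and let $t_*(R)$ be the time defined in the previous proof. The
solution $u_R$ is even in $x$ and non-decreasing in $R$. By Theorem~\ref{coll},
$u_R(\cdot,\cdot+t_*(R))\to U$ as $R\to\infty$. Hence $U$ is even.

For these data $\dot\varrho<0$, so $t_*(R)$ is continuous, and it tends to infinity
with $R$. Given $\tau>0$, we can therefore find $R'>R$ with
$t_*(R')=t_*(R)+\tau$. Letting $R\to\infty$ in the inequality $u_R\le u_{R'}$, we
get $U(t)\le U(t-\tau)$.

\smallskip
\emph{Limits in space.} Let $u\in\A_N$. For sufficiently negative $t$,
Lemma~\ref{L1} shows that the limits $u(\pm\infty,t)$ exist and do not depend on
$t$. By \eqref{asy}, they are those of $z_\xi$. We fix one such time $t_0$.

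In particular, as $t\to+\infty$, $U$ decreases to a stationary solution that
vanishes at $\pm\infty$. By (S), this limit is zero. The convergence is uniform, by
Dini's theorem.

\smallskip
\emph{Even $N$.} Let $\delta$ be given by Theorem~\ref{coll} for two layers. We have
$0\le u(t_0)\le z_{(-R,R)}+\delta$ for all large $R$. By that theorem and the decay
of $U$, for large $R$ the solution with datum $z_{(-R,R)}+\delta$ is at most
$\delta_W$ at some time. It then tends to zero uniformly, and so does $u$.

\smallskip
\emph{Odd $N$.} By (E) and \eqref{est} for one layer, a solution that starts close
to a translate of $w$ converges uniformly to a translate of $w$. For small $\delta$
and large $R$,
\[
w(\cdot-R)-\delta\le u(t_0)\le w(\cdot+R)+\delta.
\]
By comparison, $u(\cdot,\cdot+t_j)$ converges along a sequence $t_j\to+\infty$,
uniformly in $x$, to an ancient solution that lies between two fixed translates of
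$w$. This solution satisfies \eqref{finite}. It cannot have two or more layers,
since their distance would be unbounded as $t\to-\infty$. By part (a), it is a
translate of $w$. Thus $u(t_j)$ is close to a translate of $w$, and the convergence
follows.
\end{proof}

\section{The original model. Proof of Theorem~\ref{classical}}\label{cla}

Let $u$ be given by the first formula in \eqref{poles}, with distinct $p_j$. Then
$e^{-2\pi iu}=\prod_j\frac{x-\overline{p_j}}{x-p_j}$. Decomposing into partial
fractions, we get
\[
e^{-2\pi iu}=1+\sum_j\frac{2iq_jb_jM_j}{x-p_j},\qquad
M_j:=\prod_{l\ne j}\frac{p_j-\overline{p_l}}{p_j-p_l}.
\]
With our normalization, $(-\Delta)^{1/2}\arctan(x/b)=\pi x/(x^2+b^2)$. Also,
$W'(u)=\frac12\sin2\pi u$. Hence
\[
u_t=\operatorname{Re}\sum_j\frac{i\dot p_j/\pi}{x-p_j},\qquad
(-\Delta)^{1/2}u=\operatorname{Re}\sum_j\frac{q_j}{x-p_j},\qquad
W'(u)=-\operatorname{Re}\sum_j\frac{q_jb_jM_j}{x-p_j}.
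\]
Thus $u$ solves \eqref{eq} whenever the $p_j$ solve the system in \eqref{poles}.

The case $N=1$ is covered by Theorem~\ref{main}(a), so let $N\ge2$. Consider the
solutions $u^{y_\tau}$ used to construct $U_\zeta$. By uniqueness for \eqref{eq},
each of them is given by \eqref{poles}, with initial values $a=y_\tau$ and
$b_j=1$, for as long as the system is solvable.

While $d(a)\ge L_0$ and all the $b_j$ lie in $[1/2,2]$, we have $M_j=1+O(1/L_0)$.
Since $\dot b_j=\pi(1-b_j\operatorname{Re}M_j)$, this keeps $|b_j-1|\le C/L_0$.
Consequently, $\|u^{y_\tau}-z_a\|\le C/L_0$ and $|a-\xi|\le C/L_0$. But
$d(\xi)\ge2L_0$ in $[0,\tau]$. So, for $L_0$ large, $d(a)$ cannot reach $L_0$, and
the representation holds in the whole of $[0,\tau]$.

After shifting time by $\tau$, the parameters are locally bounded and
equicontinuous. The representation therefore passes to the limit, and it holds for
$U_\zeta$ when $t\le0$. By Theorem~\ref{param}, this proves \eqref{poles} for every
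element of $\A_N$.

For $U$ we argue in the same way with the even solutions $u_R$ of
Section~\ref{col}. For them $p_1=-a+ib$ and $p_2=a-ib$, and the system reduces to
the one stated for $(a,b)$. Its solutions with $a,b>0$ exist and stay positive for
all later times. Hence the formula for $U$ holds for all $t\in\R$. \qed

\appendix
\section{Non-existence of ancient multiple dislocations}\label{app}

The following result needs neither \eqref{finite} nor the parity of $W$. It shows
in particular that the solutions constructed in \cite{CDdP} are not restrictions of
ancient solutions. The proof is a version of the sliding method \cite{BN91}.

\begin{proposition}\label{osc}
Every ancient solution of \eqref{eq} satisfies $|u(x,t)-u(y,t)|\le1$ for all
$x,y,t\in\R$.
\end{proposition}

\begin{proof}
Let $\omega(r):=\sup\{u(x+h,t)-u(x,t):|h|\le r,\ x,t\in\R\}$. As $u_x$ is bounded
in $\R\times\R$, the function $\omega$ is continuous, and $\omega(0)=0$. If the
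claim fails, then $\omega(r)=1$ for some $r$.

Translating along a maximizing sequence, we obtain a bounded solution $v$ in
$\R\times\R$ and a number $h$ such that
\[
\phi(x,t):=v(x,t)+1-v(x+h,t)
\]
is non-negative and vanishes at $(0,0)$. At this point $\phi_t=0$ and, since $W'$
is periodic, the equation gives $(-\Delta)^s\phi=0$. As $\phi\ge0$, this forces
$\phi(\cdot,0)\equiv0$. Then $v(jh,0)=v(0,0)+j$ for all $j\in\Z$, which contradicts
the boundedness of $v$.
\end{proof}

\end{document}
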